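\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{exe}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ed}{\mathcal E}
\newcommand{\dq}{\bar d}

\title{Hilbert embeddings of Wasserstein spaces\\ over the circle and over metric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quadratic Wasserstein space over the circle admits a bi-Lipschitz embedding into a Hilbert space. The same holds over every finite metric graph, with a distortion that does not depend on the lengths of the edges. Together with the known obstruction in the plane, this shows that the Wasserstein space over a Riemannian manifold or a finite polyhedron embeds if and only if the dimension is at most one. Linearized optimal transport cannot give such an embedding, even on the circle. We use instead a description of the Wasserstein space of a graph as a quotient of a set of quantile functions by a group of shifts. This leads to a general theorem on quotients of subsets of a Hilbert space by isometric actions of $\R^b$. We give applications to unitary conjugacy classes, to spherical sliced distances and to the energy distance modulo translations.
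\end{abstract}

\section{Introduction}

\subsection{Main goal}\label{sec:goal}

This paper determines the manifolds over which the quadratic Wasserstein distance is equivalent to a Hilbert distance. For a complete separable metric space $(X,d)$, let $W_2(X)$ be the set of Borel probability measures on $X$ with finite second moment, with the distance
\[
d_W^2(\mu,\nu)=\inf_\pi\int d^2(x,y)\,d\pi(x,y),
\]
where $\pi$ ranges over the couplings of $\mu$ and $\nu$. We say that a metric space $(Y,d)$ \emph{embeds with distortion $D$} if there is a map $\Phi$ from $Y$ to a real Hilbert space such that
\[
d(x,y)\le|\Phi(x)-\Phi(y)|\le D\,d(x,y),\qquad x,y\in Y .
\]
It \emph{embeds} if this holds for some finite $D$, and it is \emph{Hilbertian} if one can take $D=1$. An embedding of $W_2(X)$ allows Euclidean methods to be applied to a family of measures, with all distances preserved up to a fixed factor.

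If $X$ is the line or a closed interval, quantile functions identify $W_2(X)$ isometrically with a closed convex subset of a Hilbert space; see \cite{Klo} and \cite[Section 2.2]{BGKL}. In contrast, $W_2(\R^3)$ does not embed, even coarsely \cite{ANN}. By a result of Austin and Naor, announced in \cite[Remark 8]{ANN}, $W_2(\R^2)$ does not embed either. The latter obstruction is local, so it applies to all manifolds of dimension at least two. This leaves the circle $S^1=\R/\Z$, for which, to our knowledge, the question has remained open.

The standard way to linearize $W_2(S^1)$ is to represent a measure by a transport map from a reference measure \cite{LCOT}. The following example shows that no rule of this kind is Lipschitz; it is a version of examples in \cite{Lav,MDC}. Let $\mu_t=\frac12(\delta_t+\delta_{t+1/2})$, so that $d_W(\mu_s,\mu_t)\le|s-t|$ and $\mu_{1/2}=\mu_0$. Suppose that $Z_t$ is a random variable with law $\mu_t$, defined on a fixed probability space, that $Z_{1/2}=Z_0$, and that $\E d^2(Z_s,Z_t)\le C|s-t|^2$. The events $A_t=\{Z_t=t\}$ then satisfy
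\[
\mathbb P(A_s\triangle A_t)\le16\,\E d^2(Z_s,Z_t)\le16C|s-t|^2,\qquad |s-t|\le1/4 .
\]
Subdividing $[0,1/2]$ gives $\mathbb P(A_0\triangle A_{1/2})=0$. This is absurd, because $A_{1/2}$ is the complement of $A_0$. Nor can one argue that $W_2(S^1)$ is locally isometric to a subset of a Hilbert space, since arbitrarily close measures may be joined by several geodesics \cite{BMNN}.

\subsection{Main contributions and organization}

We show that $W_2(S^1)$ nevertheless embeds. More generally, $W_2(G)$ embeds for every finite connected metric graph $G$, with distortion at most
\[
C(b)\sqrt{|V|+1},
\]
where $V$ is the set of vertices and $b$ is the number of independent cycles (Theorem \ref{theo:graph}). No density or support condition is imposed on the measures. It follows that the Wasserstein space over a manifold or a finite polyhedron embeds exactly when the dimension is at most one (Theorem \ref{theo:class}).

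The earlier positive results that apply to the circle lose either an exponent or a factor depending on the measures. Linearized transport, sliced transport and kernel mean maps are bi-H\"older on measures with bounded support; see Letrouit and M\'erigot \cite{LM} and the references therein. Uniform measures on $n$ points admit bi-Lipschitz embeddings, with distortion bounds that grow with $n$ \cite{EB,DWTFB}. Our embedding has exponent one, and its distortion is independent of the number of atoms.

Delon, Salomon and Sobolevski \cite{DSS} showed that the Wasserstein distance on the circle is the $L^2$ distance between quantile functions, minimized over a shift. We extend this formula to graphs, up to a constant factor. The problem then becomes one of embedding an orbit space, in the sense of \cite{CIM}. Quotients by shifts need not embed: Das and Rosendal \cite{DR} proved that $\ell^2(\Z)/\Z$ does not. Quantile functions, however, are monotone, and so the distance from such a function to its shifts grows at least like a power of the shift. Theorem \ref{theo:abstract}, which is the core of the paper, says that this growth is sufficient. Its proof aligns each frequency separately, using only the lower frequencies. A Hardy inequality then replaces all these alignments by a single one, with no loss in the number of scales.

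Section \ref{sec:quantile} describes $W_2(G)$ as a quotient, and Section \ref{sec:abstract} treats quotients in general. The results on Wasserstein spaces are deduced in Section \ref{sec:main}. Section \ref{sec:examples} gives three applications and Section \ref{sec:discussion} discusses the limits of the results. The Appendix contains some summation inequalities, an embedding at a single scale, and a proof of the known obstruction in dimension two.

\section{The space $W_2(G)$ as a quotient of a Hilbertian space}\label{sec:quantile}

\subsection{Quantile systems}

Let $G$ be a finite connected metric graph, with vertex set $V$, nonempty edge set $\Ed$ and path metric $d$. Loops and multiple edges are allowed, so the circle is a graph with one vertex and one edge. Each edge $e$ is parametrized by arc length, by a map $p_e:[0,\ell_e]\to G$ going from a vertex $e^-$ to a vertex $e^+$. We fix $o\in V$. The divergence of $z\in\R^{\Ed}$ is
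\[
\operatorname{div}z(v)=\sum_{e^-=v}z_e-\sum_{e^+=v}z_e,\qquad v\in V .
\]
Its range consists of the functions with zero sum. Its kernel $\mathcal Z$ has dimension $b=|\Ed|-|V|+1$. In this section all measures on $G$ have finite support.

\begin{defin}\label{def:system}
Let $\mu\in W_2(G)$.

(a) A \emph{distribution system} of $\mu$ is a family of functions $F_e(s)=c_e+\mu(p_e((0,s]))$, $s\in(0,\ell_e)$, where the constants $c_e\in\R$ are such that
\begin{equation}\label{eq:kirchhoff}
\sum_{e^-=v}F_e(0+)-\sum_{e^+=v}F_e(\ell_e-)=\mu(\{v\})-\mathbf 1_{v=o},\qquad v\in V .
\end{equation}

(b) The associated \emph{quantile system} is the family $Q=(Q_e)$ given by
\[
Q_e(u)=\operatorname{Leb}\{s\in(0,\ell_e):F_e(s)<u\},\qquad u\in\R .
\]

(c) $Y_G$ is the set of all quantile systems of finitely supported probability measures, with the distance
\[
d_Y^2(Q,Q')=\sum_{e\in\Ed}\int_\R|Q_e(u)-Q'_e(u)|^2\,du .
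\]
\end{defin}

Each $Q_e$ is nondecreasing, equals $0$ near $-\infty$ and equals $\ell_e$ near $+\infty$. Thus $d_Y$ is finite, and $Y_G$ is Hilbertian. Condition \eqref{eq:kirchhoff} prescribes $\operatorname{div}c$ to be a function with zero sum. Hence $c$ exists and is unique up to an element of $\mathcal Z$. Conversely, $Q$ determines $F$, and therefore $\mu$. The finitely supported probability measures thus correspond bijectively to the orbits of the isometric action
\[
(T_zQ)_e(u)=Q_e(u-z_e),\qquad z\in\mathcal Z .
\]
We write $\dq(\mu,\nu)$ for the infimum of $d_Y(Q,Q')$ over the quantile systems $Q$ of $\mu$ and $Q'$ of $\nu$.

\begin{lem}\label{lem:growth}
For $Q\in Y_G$, $z\in\mathcal Z\setminus\{0\}$ and $s\in(0,1]$,
\[
0<d_Y^2(T_{sz}Q,Q)\le2s\,d_Y^2(T_zQ,Q).
\]
\end{lem}

\begin{proof}
The function $h(t)=\int(Q_e(u+t)-Q_e(u))^2du$ is even, and it is positive and nondecreasing for $t>0$. Since the increments of $Q_e$ are nonnegative, $h(Nt)\ge Nh(t)$ for every integer $N\ge1$. Taking $N=\lfloor1/s\rfloor$ gives $h(st)\le h(t)/N\le2s\,h(t)$. Now sum over the edges.
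\end{proof}

\subsection{Comparison with the Wasserstein distance}

\begin{prop}\label{prop:compare}
For finitely supported $\mu,\nu\in W_2(G)$,
\[
\dq(\mu,\nu)\le d_W(\mu,\nu)\le\sqrt{|V|+1}\;\dq(\mu,\nu).
\]
\end{prop}

\begin{proof}
Let $F,F'$ be distribution systems, with quantile systems $Q,Q'$. The number $(Q'_e(u)-Q_e(u))_+^2$ is twice the area of $\{(s,t):s<t,\ F'_e(t)<u\le F_e(s)\}$. By Fubini's theorem,
\begin{equation}\label{eq:fubini}
\int_\R|Q_e-Q'_e|^2=2\iint_{0<s<t<\ell_e}\big[(F_e(s)-F'_e(t))_++(F'_e(s)-F_e(t))_+\big]\,ds\,dt .
\end{equation}
Take an optimal coupling of $\mu$ and $\nu$, and route each of its finitely many atoms along a shortest path. When $p_e(s)$ is not an atom of $\mu+\nu$, let $J_e(s)$ be the net mass crossing it in the direction of $e$. If $F$ is a distribution system of $\mu$, conservation of mass along the edges and at the vertices shows that $F-J$ agrees almost everywhere with a distribution system $F'$ of $\nu$. For almost all $s<t$,
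\[
F_e(s)-F'_e(t)=J_e(s)-\nu(p_e((s,t])),\qquad F'_e(s)-F_e(t)=-J_e(t)-\nu(p_e((s,t])).
\]
A path entering the segment $p_e([s,t])$ either stops in it or traverses it. Hence the integrand in \eqref{eq:fubini} is at most the mass of the paths traversing this segment, in either direction. After integration and summation over $e$, each path contributes its mass times the sum of the squared lengths of its pieces in the edges. This sum is at most the squared length of the path, which proves the first inequality.

For the second, let $Q,Q'$ be any quantile systems of $\mu,\nu$. Choose $R\ge1$ larger than all the values of $|F_e|$ and $|F'_e|$. Let $\gamma$ be the sum over $e$ of the images of Lebesgue measure on $[-R,R]$ under $(p_e\circ Q_e,p_e\circ Q'_e)$. Then $\gamma$ has finite support and $\int d^2\,d\gamma\le d_Y^2(Q,Q')$. By \eqref{eq:kirchhoff}, its marginals are $\mu+\kappa$ and $\nu+\kappa$, where
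\[
\kappa=\sum_{v\in V}\big(R\deg(v)-\mathbf 1_{v=o}\big)\delta_v .
\]
Regard $\gamma$ as a flow in a finite directed network, with one arc for each atom of $\gamma$. Each vertex of $G$ is a single node, with net supply $\mu(\{v\})-\nu(\{v\})$. Every other point is split into a source node and a sink node. Decompose the flow into cycles and simple paths from supply nodes to demand nodes \cite[Theorem 3.5]{AMO}, and discard the cycles. Together with the mass $\min(\mu(\{v\}),\nu(\{v\}))$ left at each vertex, the endpoints of the paths give a coupling of $\mu$ and $\nu$. All intermediate nodes of a path belong to $V$, so it has at most $|V|+1$ arcs. The Cauchy--Schwarz inequality yields $d_W^2(\mu,\nu)\le(|V|+1)\int d^2\,d\gamma$.
\end{proof}

\section{Quotients by escaping actions}\label{sec:abstract}

\subsection{Statement and reduction to one parameter}

Let $(T_\theta)$ be an action of $\R^b$ by isometries on a metric space $(Y,d)$, and put $\rho_x(\theta)=d(T_\theta x,x)$.

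\begin{defin}\label{def:escaping}
Let $K\ge1$ and $0<\alpha\le1/2$. The action is \emph{$(K,\alpha)$-escaping} if, for all $x\in Y$, $\theta\ne0$ and $s\in(0,1]$,
\begin{equation}\label{eq:escape}
0<\rho_x(s\theta)\le Ks^\alpha\rho_x(\theta).
\end{equation}
\end{defin}

For such an action, $\rho_x$ is even and subadditive, and it tends to $0$ at the origin along each coordinate axis. It is therefore continuous. It has a positive minimum on the unit sphere, so it tends to infinity at infinity, by \eqref{eq:escape}. Consequently
\[
\dq(x,y)=\min_{\theta}d(T_\theta x,y)
\]
is well defined, and it is a distance on the orbit space $Y/\R^b$.

\begin{theo}\label{theo:abstract}
If $Y$ is Hilbertian and the action is $(K,\alpha)$-escaping, then $Y/\R^b$ embeds with a distortion depending only on $b$, $K$ and $\alpha$.
\end{theo}

We first reduce to $b=1$, by induction. The quotient $(Y_1,d_1)$ of $Y$ by the first factor of $\R\times\R^{b-1}$ carries an isometric action of $\R^{b-1}$. This action is $(K,\alpha)$-escaping, as one sees by minimizing \eqref{eq:escape} over the first coordinate. The case $b=1$ gives a Hilbertian distance $d_2$ with $d_1\le d_2\le Dd_1$, where $D=D(K,\alpha)$. As in \cite{AMM}, apply an invariant mean on the abelian group $\R^{b-1}$ to the bounded function $\theta\mapsto d_2^2(T_\theta x,T_\theta y)$. Squared Hilbertian distances are characterized by the linear inequalities of negative type \cite{Sch}, which the mean preserves. We may therefore assume that $d_2$ is invariant. The action on $(Y_1,d_2)$ is then $(DK,\alpha)$-escaping, and the induction hypothesis applies.

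For the rest of this section $b=1$. The symbols $\lesssim$ and $\asymp$ denote bounds with constants depending only on $K$ and $\alpha$.

\subsection{Dyadic decomposition}

Identify $Y$ with a subset of a Hilbert space $H$ equal to its closed affine hull. The action extends uniquely to a continuous action on $H$ by affine isometries, $T_\theta x=U_\theta x+\beta(\theta)$. By Stone's theorem, $H$ is the orthogonal sum of the space $H_{-\infty}$ of $U$-fixed vectors and of the invariant subspaces $H_k$, $k\in\Z$, corresponding to the frequencies $2^k\le|\omega|<2^{k+1}$.

On $H_{-\infty}$ the action is translation by $\theta\tau$, for some vector $\tau$. The part of $H_{-\infty}$ orthogonal to $\tau$ is not moved, and it contributes a separate squared Hilbert distance to $\dq^2$. We may discard it and assume that $H_{-\infty}=\R\tau$. Let
\[
I=\{-\infty\}\cup\Z\ \text{ if }\tau\ne0,\qquad I=\Z\ \text{ if }\tau=0 .
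\]
On $H_k$, $k\in\Z$, the action has a fixed point. Indeed, commutativity gives $(\mathrm{Id}-U_t)\beta(\theta)=(\mathrm{Id}-U_\theta)\beta(t)$, and $\mathrm{Id}-U_t$ is invertible on $H_k$ for $t=2^{-k}$. For a point $x\in Y$, let $x_k$ be its component in $H_k$, measured from this fixed point. Thus $(T_\theta x)_k=U_\theta x_k$. For a difference $v=x-y$, we write $v_j$ for its component in $H_j$, so that $|v|^2=\sum_{j\in I}|v_j|^2$.

\begin{defin}
For $x\in Y$, let $m_{-\infty}=|\tau|^2$ and $m_k=4^k|x_k|^2$ for $k\in\Z$. Put
\[
\lambda_k=\Big(\sum_{j\in I,\ j\le k}m_j\Big)^{1/2}\quad(k\in I),\qquad\sigma_k=2^{-k}\lambda_k\quad(k\in\Z).
\]
We write $\lambda_k(x)$ and $\sigma_k(x)$ when the point has to be specified.
\end{defin}

These quantities are constant on orbits, and $|x_k|\le\sigma_k$. By the spectral theorem, for $j\in I$,
\begin{equation}\label{eq:block}
|(T_\theta x-x)_j|\le2|\theta|\sqrt{m_j},\qquad\text{and}\qquad|(T_\theta x-x)_j|\ge\tfrac12|\theta|\sqrt{m_j}\ \text{ if }|\theta|\le2^{-j}.
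\end{equation}
So $\lambda_k$ measures the speed of the orbit in the frequencies below $2^{k+1}$.

\begin{lem}\label{lem:sizes}
Let $x\in Y$ and let $j\le k$ be integers. Then

(a) $0<\sigma_k<\infty$ and $\sum_{i>k}|x_i|^2<\infty$;

(b) $\sigma_k\lesssim2^{-\alpha(k-j)}\sigma_j$, that is, $\lambda_k\lesssim2^{(1-\alpha)(k-j)}\lambda_j$;

(c) $(\lambda_k/\lambda_j)^\alpha\sigma_k\lesssim\sigma_j$.
\end{lem}

\begin{proof}
Let $\rho=\rho_x(2^{-k})$ and $t^2=\sum_{i>k}|x_i|^2$. From \eqref{eq:block}, $\sigma_k\le2\rho$. If $|\omega|\ge2^{k+1}$, the average of $2-2\cos(\omega\theta)$ over $\theta\in[0,2^{-k}]$ is at least $1$. Averaging $\rho_x^2$ over this interval and using \eqref{eq:escape}, we get $t\le K\rho$. For $L\ge1$ it follows that
\[
\rho\le KL^{-\alpha}\rho_x(L2^{-k})\le KL^{-\alpha}(2L\sigma_k+2t)\le2KL^{1-\alpha}\sigma_k+2K^2L^{-\alpha}\rho .
\]
The choice $L^\alpha=4K^2$ shows that $\sigma_k\asymp\rho_x(2^{-k})$. This gives (a) and, by \eqref{eq:escape}, (b). By (b), the left side of (c) is $\lesssim2^{-\alpha^2(k-j)}\sigma_j$.
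\end{proof}

\begin{defin}
For $x\in Y$ and $k\in I$, define a seminorm on $H$ by
\[
\|v\|_k^2=\sum_{j\in I,\ j\le k}\Big(\frac{\lambda_j(x)}{\lambda_k(x)}\Big)^{2\alpha}|v_j|^2 .
\]
Let also $\varphi(t)=\min(t,t^{\alpha^2})$ for $t\ge0$.
\end{defin}

The weights discount the lower frequencies according to their speed. The next lemma shows that the orbit still goes to infinity in the discounted seminorm.

\begin{lem}\label{lem:orbit}
For $k\in\Z$ and $\theta\in\R$,
\[
\sigma_k\,\varphi(2^k|\theta|)\lesssim\|T_\theta x-x\|_k\le2\lambda_k|\theta| .
\]
\end{lem}

\begin{proof}
The upper bound follows from \eqref{eq:block}. Let $i$ be the largest integer such that $i\le k$ and $|\theta|\le2^{-i}$. By \eqref{eq:block} and Lemma \ref{lem:sums}(a),
\[
\|T_\theta x-x\|_k^2\ge\frac{\theta^2}{4\lambda_k^{2\alpha}}\sum_{j\le i}m_j\lambda_j^{2\alpha}\gtrsim\theta^2\lambda_k^2\Big(\frac{\lambda_i}{\lambda_k}\Big)^{2+2\alpha}.
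\]
If $i=k$, this is the claim. Otherwise $2^{k-i}\asymp2^k|\theta|$, and Lemma \ref{lem:sizes}(b) gives $(\lambda_i/\lambda_k)^{1+\alpha}\gtrsim(2^k|\theta|)^{\alpha^2-1}$, from which the claim follows.
\end{proof}

\subsection{Alignment of the frequencies}

Fix $x,y\in Y$. Unless otherwise indicated, $m_k$, $\lambda_k$, $\sigma_k$ and $\|\cdot\|_k$ are those of $x$.

\begin{defin}
For $k\in\Z$, let
\[
\Delta_k(\theta)=|(T_\theta x-y)_k|^2+|x_k|^2\min\Big(1,\frac{\|T_\theta x-y\|_k^2}{\sigma_k^2}\Big),\qquad\Delta_k=\inf_{\theta\in\R}\Delta_k(\theta).
\]
\end{defin}

\begin{prop}\label{prop:align}
$\sum_{k\in\Z}\Delta_k\asymp\dq^2(x,y)$.
\end{prop}

\begin{proof}
Note that $|x_k|^2/\sigma_k^2=m_k/\lambda_k^2$. For every $v\in H$, Lemma \ref{lem:sums}(c) gives
\begin{equation}\label{eq:carleson}
\sum_{k\in\Z}\frac{|x_k|^2}{\sigma_k^2}\sum_{j\le k}\Big(\frac{\lambda_j}{\lambda_k}\Big)^{2\alpha}|v_j|^2\le\Big(1+\frac1\alpha\Big)\sum_j|v_j|^2 .
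\end{equation}
Taking $v=T_\theta x-y$ with an optimal $\theta$ proves the upper bound.

For the lower bound, let $(\theta_k)_{k\in\Z}$ be any sequence such that $M=\sum_k\Delta_k(\theta_k)$ is finite. We must show that $\dq^2(x,y)\lesssim M$. If $\tau\ne0$, define $\theta_{-\infty}$ by $(T_{\theta_{-\infty}}x-y)_{-\infty}=0$. Let $\varepsilon\in(0,1)$ be a constant depending only on $K$ and $\alpha$, to be fixed in Step 2. Call an integer $k$ \emph{good} if $\|T_{\theta_k}x-y\|_k\le\varepsilon\sigma_k$.

\medskip\noindent
\emph{Step 1: the indices that are not good.} For every $k\in\Z$ and $\theta\in\R$,
\begin{equation}\label{eq:anytheta}
\Delta_k(\theta)\le\big(|(T_{\theta_k}x-y)_k|+2|x_k|\big)^2+|x_k|^2\le2\Delta_k(\theta_k)+9|x_k|^2 .
\end{equation}
If $k$ is not good, then $|x_k|^2\le\varepsilon^{-2}\Delta_k(\theta_k)$, so that
\begin{equation}\label{eq:notgood}
\sup_\theta\Delta_k(\theta)\le11\varepsilon^{-2}\Delta_k(\theta_k).
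\end{equation}
If no index is good, we conclude by taking $\theta=\theta_{-\infty}$, or any $\theta$ when $\tau=0$.

Otherwise fix a good index $n$. For every integer $k<n$ that is not good, replace $\theta_k$ by $\theta_n$. By \eqref{eq:notgood}, the new sequence satisfies $\sum_k\Delta_k(\theta_k)\le11\varepsilon^{-2}M$. We have
\begin{equation}\label{eq:nested}
\|v\|_j\le(\lambda_k/\lambda_j)^\alpha\|v\|_k,\qquad j\le k .
\end{equation}
Hence Lemma \ref{lem:sizes}(c) gives a constant $C$, independent of $\varepsilon$, such that
\begin{equation}\label{eq:small}
\|T_{\theta_k}x-y\|_j\le C\varepsilon\sigma_j\qquad\text{for all integers }j\le k\le n .
\end{equation}

\medskip\noindent
\emph{Step 2: comparison of two shifts.} For $k\in I$ with $k\le n$, put $g_k=\|T_{\theta_k}x-y\|_k/\lambda_k$. In particular $g_{-\infty}=0$. For $j\le k\le n$,
\begin{equation}\label{eq:triangle}
\|T_{\theta_j-\theta_k}x-x\|_j\le\|T_{\theta_j}x-y\|_j+\|T_{\theta_k}x-y\|_j .
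\end{equation}
When $j$ is an integer, the right side is at most $2C\varepsilon\sigma_j$. We fix $\varepsilon$ so small that $C\varepsilon\le1$ and that this bound forces $|\theta_j-\theta_k|\le2^{-j}$, by Lemma \ref{lem:orbit}. The same lemma then shows that the left side of \eqref{eq:triangle} is $\gtrsim\lambda_j|\theta_j-\theta_k|$. When $j=-\infty$, it is equal to $\lambda_j|\theta_j-\theta_k|$. In both cases \eqref{eq:nested} yields
\begin{equation}\label{eq:pair}
|\theta_j-\theta_k|\lesssim g_j+(\lambda_k/\lambda_j)^{1+\alpha}g_k,\qquad j\le k\le n .
\end{equation}
Moreover, by \eqref{eq:small}, the truncation in $\Delta_k(\theta_k)$ is inactive for $k\le n$. Thus $m_kg_k^2\le\Delta_k(\theta_k)$, and
\begin{equation}\label{eq:g}
\sum_{k\le n}m_kg_k^2\lesssim M .
\end{equation}

\medskip\noindent
\emph{Step 3: a common shift.} Let $(Af)_k=\lambda_k^{-2}\sum_{j\le k}m_jf_j$. By Lemma \ref{lem:sums}(d), $A$ has norm at most $\sqrt6$ on the weighted space $\ell^2(\{k\in I:k\le n\},m)$. Define
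\[
\bar\theta_k=\lambda_k^{-2}\sum_{j\le k}m_j\theta_j,\qquad u_k=\theta_k-\bar\theta_k .
\]
By \eqref{eq:pair}, \eqref{eq:g} and Lemma \ref{lem:sums}(b) with $s=1+\alpha$, this series converges absolutely and $|u_k|\lesssim(Ag)_k+g_k$. Therefore $\sum_{k\le n}m_ku_k^2\lesssim M$.

For every integer $k\le n$, the definition of $\bar\theta_k$ gives
\[
\lambda_{k-1}^2(\bar\theta_k-\bar\theta_{k-1})=m_ku_k .
\]
Also $\lambda_k\lesssim\lambda_{k-1}$, by Lemma \ref{lem:sizes}(b). Summing these increments, we obtain
\[
|\theta_j-\bar\theta_n|\lesssim|u_j|+\sum_{j\le k\le n}\frac{m_k|u_k|}{\lambda_k^2}=|u_j|+(A^*|u|)_j,\qquad j\le n .
\]
This includes $j=-\infty$, because $\bar\theta_k\to\theta_{-\infty}$ as $k\to-\infty$ when $\tau\ne0$. Since $A^*$ has the same norm as $A$,
\[
\sum_{j\le n}m_j|\theta_j-\bar\theta_n|^2\lesssim M .
\]

Now take $\theta=\bar\theta_n$. For $j\le n$, \eqref{eq:block} gives
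\[
|(T_\theta x-y)_j|\le|(T_{\theta_j}x-y)_j|+2\sqrt{m_j}\,|\theta_j-\theta| .
\]
For the indices larger than $n$ we use \eqref{eq:anytheta} and \eqref{eq:notgood}. Altogether,
\[
\dq^2(x,y)\lesssim M+\sum_{k>n,\ k\text{ good}}|x_k|^2 ,
\]
with a constant independent of $n$. If there is a largest good index, we take it as $n$. If not, we let $n\to\infty$ along the good indices and use Lemma \ref{lem:sizes}(a).
\end{proof}

\subsection{Construction of the embedding}

It remains to compare each $\Delta_k$ with a squared Hilbert distance, up to summable errors.

\begin{defin}
For $n,k\in\Z$, let $Y_{n,k}=\{x\in Y:x_k\ne0,\ |\log_2\lambda_k(x)-n|\le2\}$. For $x\in Y_{n,k}$, put
\[
w_{n,k}(x)=\Big(\frac{x_k}{|x_k|},\ \big(2^{k-n}(2^{-n}\lambda_j(x))^\alpha x_j\big)_{j\in I,\ j\le k}\Big),
\]
where $x_{-\infty}$ is the component of $x$ in $\R\tau$.
\end{defin}

For $x,y\in Y$ and $k\in\Z$, let
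\[
\xi_k=\big||x_k|-|y_k|\big|,\qquad\eta_k=|\sigma_k(x)-\sigma_k(y)| .
\]
We have $\xi_k\le|(T_\theta x-y)_k|$ for every $\theta$. The triangle inequality in $\ell^2$ gives $\eta_k^2\le\sum_{j\in\Z,\,j\le k}4^{j-k}\xi_j^2$. Hence
\begin{equation}\label{eq:xieta}
\tfrac34\sum_k\eta_k^2\le\sum_k\xi_k^2\le\dq^2(x,y).
\end{equation}
For $s,t>0$ we have $|s^\alpha-t^\alpha|\le\max(s,t)^{\alpha-1}|s-t|$. Since $|y_j|\le2^{-j}\lambda_j(y)$, it follows that
\begin{equation}\label{eq:weights}
|\lambda_j(x)^\alpha-\lambda_j(y)^\alpha|\,|y_j|\le\max(\lambda_j(x),\lambda_j(y))^\alpha\,\eta_j,\qquad j\in\Z .
\end{equation}
For $j=-\infty$ the left side is zero.

In particular, the differences $w_{n,k}(x)-w_{n,k}(y)$ are square summable, so the range of $w_{n,k}$ lies in an affine Hilbert space. On this space let $S_t$ act by $U_{2^{-k}t}$ on each coordinate, except that the coordinate $j=-\infty$ is translated by $2^{-n}(2^{-n}|\tau|)^\alpha t\tau$. Then
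\[
S_tw_{n,k}(x)=w_{n,k}(T_{2^{-k}t}x),
\]
and the linear part of $S_t$ is within $2|t|$ of the identity in operator norm. Since $2^n\asymp\lambda_k(x)$, Lemma \ref{lem:orbit} gives $\varphi(|t|)\lesssim|S_tw-w|\lesssim|t|$ on the range of $w_{n,k}$. We can therefore apply Lemma \ref{lem:single}. After composition with $w_{n,k}$, it gives Hilbert-valued maps $\Psi_{n,k}$ on $Y_{n,k}$, constant on orbits, such that
\begin{equation}\label{eq:Psi}
|\Psi_{n,k}(x)|\lesssim1,\qquad|\Psi_{n,k}(x)-\Psi_{n,k}(y)|\asymp\inf_\theta\min\big(1,|w_{n,k}(T_\theta x)-w_{n,k}(y)|\big).
\end{equation}

\begin{defin}
Let $\psi(t)=(1-|t|)_+$. For $x\in Y_{n,k}$, put
\[
\Phi_{n,k}(x)=\psi(\log_2\lambda_k(x)-n)\,|x_k|\,\Psi_{n,k}(x),
\]
and put $\Phi_{n,k}(x)=0$ for $x\notin Y_{n,k}$. Finally, let $\Phi(x)=\big((|x_k|)_{k\in\Z},(\Phi_{n,k}(x))_{n,k\in\Z}\big)$.
\end{defin}

\begin{proof}[Proof of Theorem \ref{theo:abstract}]
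Fix $x,y\in Y$ and let $B_k^2=\sum_n|\Phi_{n,k}(x)-\Phi_{n,k}(y)|^2$. We will find numbers $r_k\ge0$ such that
\begin{equation}\label{eq:goal}
B_k+r_k\asymp\sqrt{\Delta_k}+r_k,\qquad\sum_kr_k^2\lesssim\sum_k\xi_k^2 .
\end{equation}
By Proposition \ref{prop:align} and \eqref{eq:xieta}, this implies
\[
|\Phi(x)-\Phi(y)|^2=\sum_k(\xi_k^2+B_k^2)\asymp\sum_k(\xi_k^2+\Delta_k)\asymp\dq^2(x,y).
\]
After subtracting its value at a base point and rescaling, $\Phi$ is then the required embedding.

Call $k$ \emph{regular} if $x_k$ and $y_k$ are nonzero and both ratios $|x_k|/|y_k|$ and $\sigma_k(x)/\sigma_k(y)$ belong to $[1/2,2]$. If $k$ is not regular, then $|x_k|+|y_k|\le3(\xi_k+\eta_k)$. Both $B_k$ and $\sqrt{\Delta_k}$ are $\lesssim|x_k|+|y_k|$, so we can take $r_k=\xi_k+\eta_k$.

If $k$ is regular, put
\[
R_k^2=\sum_{j\in\Z,\ j\le k}\bigg[\Big(\frac{\lambda_j(x)}{\lambda_k(x)}\Big)^{2\alpha}+\Big(\frac{\lambda_j(y)}{\lambda_k(y)}\Big)^{2\alpha}\bigg]\eta_j^2,\qquad r_k=\xi_k+\eta_k+\frac{|x_k|}{\sigma_k(x)}R_k .
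\]
Here $|x_k|/\sigma_k(x)\asymp|y_k|/\sigma_k(y)$. Apply the summation in \eqref{eq:carleson} to $x$ and to $y$, with $\eta_j$ in place of $|v_j|$. Together with \eqref{eq:xieta}, this proves the second part of \eqref{eq:goal}.

To prove the first part, fix a regular $k$. There are at most three integers $n$ for which $\Phi_{n,k}(x)$ or $\Phi_{n,k}(y)$ has a nonzero factor $\psi$. For each of them, both $x$ and $y$ belong to $Y_{n,k}$. Fix such an $n$ and consider $w_{n,k}(T_\theta x)-w_{n,k}(y)$. The norm of its first component, multiplied by $|x_k|$, differs from $|(T_\theta x-y)_k|$ by at most $\xi_k$. Its second component is
\[
2^{k-n-n\alpha}\Big(\lambda_j(x)^\alpha(T_\theta x-y)_j\Big)_{j\le k}+2^{k-n-n\alpha}\Big((\lambda_j(x)^\alpha-\lambda_j(y)^\alpha)\,y_j\Big)_{j\le k}.
\]
The first term has norm $\asymp\|T_\theta x-y\|_k/\sigma_k(x)$. By \eqref{eq:weights}, the second has norm $\lesssim R_k/\sigma_k(x)$. The first component has norm at most $2$, so, up to constants, the truncation in \eqref{eq:Psi} affects only the second component. Taking the infimum over $\theta$, we get
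\begin{equation}\label{eq:P}
P_n+r_k\asymp\sqrt{\Delta_k}+r_k,\qquad\text{where }P_n=|x_k|\,|\Psi_{n,k}(x)-\Psi_{n,k}(y)| .
\end{equation}
Finally, $\psi$ is $1$-Lipschitz and $|x_k|\le\sigma_k(x)$. Hence the scalar factors in $\Phi_{n,k}(x)$ and $\Phi_{n,k}(y)$ differ by at most
\[
\xi_k+|x_k|\,|\log_2\sigma_k(x)-\log_2\sigma_k(y)|\lesssim\xi_k+\eta_k .
\]
Since $\Psi_{n,k}$ is bounded, it follows that
\[
\Big||\Phi_{n,k}(x)-\Phi_{n,k}(y)|-\psi(\log_2\lambda_k(x)-n)P_n\Big|\lesssim r_k .
\]
The factor $\psi(\log_2\lambda_k(x)-n)$ is at most $1$, and it is at least $1/2$ for some $n$. So \eqref{eq:P} gives the first part of \eqref{eq:goal}.
\end{proof}

\section{Embedding of Wasserstein spaces}\label{sec:main}

\begin{theo}\label{theo:graph}
Let $G$ be a finite connected metric graph with vertex set $V$ and $b$ independent cycles. Then $W_2(G)$ embeds into a Hilbert space with distortion at most $C(b)\sqrt{|V|+1}$, where $C(b)$ depends only on $b$ and $C(0)=1$. In particular, $W_2(S^1)$ embeds.
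\end{theo}

\begin{proof}
By Lemma \ref{lem:growth}, the action of $\mathcal Z\cong\R^b$ on the Hilbertian space $Y_G$ is $(\sqrt2,1/2)$-escaping. Theorem \ref{theo:abstract} embeds the quotient with distortion $C(b)$; for $b=0$ the quotient is $Y_G$ itself. By Proposition \ref{prop:compare}, this embeds the finitely supported measures with the stated distortion. They are dense in $W_2(G)$, and the embedding extends by continuity with the same bounds.
\end{proof}

\begin{theo}\label{theo:class}
Let $X$ be a complete connected Riemannian manifold, possibly with boundary, or a finite connected Euclidean simplicial complex with its length metric. Then $W_2(X)$ admits a bi-Lipschitz embedding into a Hilbert space if and only if $\dim X\le1$.
\end{theo}

\begin{proof}
If $\dim X\le1$, then $X$ is a point, a closed interval (possibly unbounded) or a finite metric graph. Intervals are covered by the quantile isometry \cite{Klo,BGKL}, and graphs by Theorem \ref{theo:graph}. If $\dim X\ge2$, then $X$ contains a bi-Lipschitz copy of $[0,1]^2$. By push-forward, $W_2(X)$ contains a bi-Lipschitz copy of $W_2([0,1]^2)$, which does not embed by Proposition \ref{prop:plane}.
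\end{proof}

\section{Examples of applications}\label{sec:examples}

\begin{exe}[Unitary conjugacy classes]
For Hermitian matrices, the ordered eigenvalues form an isometric invariant of conjugacy classes. Eigenvalues of unitary matrices have no such order. By the Hoffman--Wielandt theorem \cite{HW}, the Hilbert--Schmidt distance between two conjugacy classes of $U(n)$, with eigenvalues $(a_i)$ and $(a'_i)$, is
\[
\min_{\pi\in S_n}\Big(\sum_{i=1}^n|a_i-a'_{\pi(i)}|^2\Big)^{1/2}.
\]
This is $\sqrt n$ times the Wasserstein distance between the spectral measures, for the chordal metric. Chordal distance and arc length agree within a factor $\pi/2$. Hence the space of conjugacy classes of $U(n)$ embeds with distortion independent of $n$, and so does the flat orbifold $(S^1)^n/S_n$.
\end{exe}

\begin{exe}[Slicing along circles]
The spherical sliced Wasserstein distance of \cite{SSW} has the form $\big(\int d_W^2(P_\omega\#\mu,P_\omega\#\nu)\,d\omega\big)^{1/2}$, where the maps $P_\omega$ take values in a circle. If $\Phi$ embeds $W_2(S^1)$, then $\mu\mapsto(\Phi(P_\omega\#\mu))_\omega$ embeds this distance into a Hilbert-valued $L^2$ space. The distortion is independent of the dimension of the sphere.
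\end{exe}

\begin{exe}[Energy distance modulo translations]
On probability measures on $\R^b$ with finite first moment, the energy distance is defined by
\[
d^2(\mu,\nu)=2\E|Z_1-Z_2|-\E|Z_1-Z_1'|-\E|Z_2-Z_2'|,
\]
where $Z_1,Z_1'\sim\mu$ and $Z_2,Z_2'\sim\nu$ are independent. It is a Hilbertian distance \cite{SR}. For the action by translations,
\[
\rho_\mu^2(\theta)=2\E|Z_1-Z_1'+\theta|-2\E|Z_1-Z_1'| .
\]
This function is convex and vanishes only at $0$, so the action is $(1,1/2)$-escaping. By Theorem \ref{theo:abstract}, the energy distance minimized over translations embeds with a distortion depending only on $b$.
\end{exe}

\section{The circle compared with the line}\label{sec:discussion}

On the line, the embedding is isometric and its image is convex. Theorem \ref{theo:graph} recovers the first property up to a constant, which we have not tried to optimize. It says nothing about the second, and we do not know whether $W_2(S^1)$ is bi-Lipschitz equivalent to a convex subset of a Hilbert space. The example of Section \ref{sec:goal} does not apply to our map, because the map never selects one quantile system for each measure: every $\Psi_{n,k}$ is built from an integral over a whole orbit.

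Some dependence on the graph is unavoidable, since $G$ is isometric to the set of Dirac masses in $W_2(G)$ and finite graphs do not embed with uniformly bounded distortion. We do not determine the best dependence on $b$ and $|V|$. The proof is also specific to the quadratic cost, as it uses the spectral theorem and Gaussian kernels.

\appendix
\section{Appendix}

\subsection{Weighted sums and Hardy's inequality}

The following bounds are classical. We use the notation of Section \ref{sec:abstract}, with indices in $I$.

\begin{lem}\label{lem:sums}
\ \\
(a) $\sum_{j\le k}m_j\lambda_j^{2\alpha}\ge\lambda_k^{2+2\alpha}/(1+\alpha)$.\\
(b) $\sum_{j\le k}m_j\lambda_j^{-s}\le\frac2{2-s}\lambda_k^{2-s}$ for $0\le s<2$.\\
(c) $\sum_{k\ge j}m_k\lambda_k^{-2-s}\le(1+\frac2s)\lambda_j^{-s}$ for $s>0$.\\
(d) The operator $(Af)_k=\lambda_k^{-2}\sum_{j\le k}m_jf_j$ has norm at most $\sqrt6$ on $\ell^2(\{k\le n\},m)$.
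\end{lem}

\begin{proof}
The intervals $(\lambda_j^2-m_j,\lambda_j^2]$, $j\le k$, partition $(0,\lambda_k^2]$. Parts (a) and (b) follow by comparison with the integrals of $t^\alpha$ and $t^{-s/2}$. In (c), the term $k=j$ is at most $\lambda_j^{-s}$, and the sum of the others is at most $\int_{\lambda_j^2}^\infty t^{-1-s/2}dt$. For $f_j=1/\lambda_j$, parts (b) and (c) give $Af\le2f$ and $A^*f\le3f$. Schur's test yields (d).
\end{proof}

\subsection{Embedding at a single scale}

We average a Gaussian kernel over the group. This is a standard way to construct invariant kernels; see \cite{HB}. What has to be checked is that the averaging does not contract small distances.

\begin{lem}\label{lem:single}
Let $(S_t)_{t\in\R}$ be a group of affine isometries of a Hilbert space, whose linear parts satisfy $\|\tilde U_t-\mathrm{Id}\|\le2|t|$. Let $\Omega$ be an invariant subset and $c>0$ a constant such that
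\begin{equation}\label{eq:hyp}
c\,\varphi(|t|)\le|S_tw-w|\le|t|/c,\qquad w\in\Omega,\ t\in\R .
\end{equation}
Then there is a Hilbert-valued map $\Psi$ on $\Omega$, constant on orbits, such that
\[
|\Psi(w)|\lesssim1,\qquad|\Psi(w)-\Psi(w')|\asymp\min\big(1,\inf_t|S_tw-w'|\big),
\]
with constants depending only on $c$ and $\alpha$.
\end{lem}

\begin{proof}
Let $\varepsilon\in(0,1)$, to be fixed at the end in terms of $c$ and $\alpha$. Divide the norm by $\varepsilon$ and replace $S_t$ by $S_{\varepsilon t}$. This preserves \eqref{eq:hyp}, because $\varphi$ is concave and $\varphi(0)=0$. It changes the truncated distance by a factor at most $1/\varepsilon$. We may thus assume that $\|\tilde U_t-\mathrm{Id}\|\le2\varepsilon|t|$. The constants below do not depend on $\varepsilon$.

Let $f(p)=e^{-|p|^2}$ and
\[
\mathcal K(w,w')=\int_\R f(S_tw-w')\,dt=\lim_{R\to\infty}\frac1R\int_0^R\!\!\int_0^Rf(S_sw-S_tw')\,ds\,dt .
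\]
By \eqref{eq:hyp}, the integral is finite and $\mathcal K(w,w)\asymp1$. The first expression shows that $\mathcal K$ is invariant in each variable. The second shows that it is positive definite, since the Gaussian kernel is \cite{Sch}. Hence $\mathcal K(w,w')=\langle\Psi(w),\Psi(w')\rangle$ for a bounded map $\Psi$, constant on orbits.

Given $w$ and $w'$, move $w$ along its orbit so that $v=w'-w$ has minimal norm. Put $p_t=S_tw-w$. We have $|S_tw-w'|\ge|v|$ and $|S_tw-w'|\ge|p_t|-|v|$, and therefore $|S_tw-w'|^2\ge|v|^2/2+|p_t|^2/8$. It follows that $\mathcal K(w,w')\lesssim e^{-|v|^2/2}$. So there is $L=L(c,\alpha)\ge1$ such that $|\Psi(w)-\Psi(w')|\asymp1$ whenever $|v|\ge L$.

Suppose now that $|v|\le L$. The orbit of $w$ is a Lipschitz curve, hence differentiable almost everywhere. By the group law it is differentiable everywhere, with derivative $\tilde U_t\dot w$ for some vector $\dot w$. We have
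\[
c\le|\dot w|\le1/c,\qquad|p_t-t\dot w|\le\varepsilon t^2/c,\qquad\langle v,\dot w\rangle=0,
\]
where the last relation comes from the minimality of $|v|$. Define
\begin{align*}
\Gamma(p,a,a')&=f(p)-f(p+a)-f(p-a')+f(p+a-a')\\
&=-\int_0^1\!\!\int_0^1D^2f(p+ra-sa')[a,a']\,dr\,ds .
\end{align*}
Then
\[
|\Psi(w)-\Psi(w')|^2=\int_\R\Gamma(p_t,\tilde U_tv,v)\,dt .
\]
On the other hand, since $v\perp\dot w$,
\begin{equation}\label{eq:model}
\int_\R\Gamma(t\dot w,v,v)\,dt=\frac{2\sqrt\pi}{|\dot w|}\big(1-e^{-|v|^2}\big)\asymp|v|^2 .
\end{equation}
The Hessian $D^2f(p)=(4p\otimes p-2\,\mathrm{Id})f(p)$ is Lipschitz and has norm $\lesssim e^{-|p|^2/2}$, with absolute constants. Using also $|\tilde U_tv-v|\le2\varepsilon|t||v|$, we find that the two integrands differ by at most a constant times
\[
|v|^2\min\Big(\varepsilon(1+t^2),\ \exp\big(-\tfrac12(c\,\varphi(|t|)-2L)_+^2\big)\Big).
\]
The integral of this minimum depends only on $\varepsilon$, $c$ and $\alpha$. It tends to $0$ with $\varepsilon$, by dominated convergence. For small enough $\varepsilon$, \eqref{eq:model} therefore gives $|\Psi(w)-\Psi(w')|^2\asymp|v|^2$.
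\end{proof}

\subsection{The obstruction in dimension two}

The next statement is due to Austin and Naor; see \cite[Remark 8]{ANN}. As their manuscript is unpublished, we derive it from the following theorem of Naor and Schechtman \cite{NS}: every embedding into $L^1$ of the probability measures on $\{0,\dots,n\}^2$, with the $1$-Wasserstein distance, has distortion at least a universal constant times $\sqrt{\log n}$.

\begin{prop}\label{prop:plane}
$W_2([0,1]^2)$ does not embed into a Hilbert space.
\end{prop}

\begin{proof}
Suppose that it embeds with distortion $D$. By scaling, so does $W_2(\{0,\dots,n\}^2)$ for every $n$. Let $\mu_0$ be the uniform measure on this grid, and let $\mathcal F$ be the space of functions on the grid with zero sum. For $f\in\mathcal F$, let $\|f\|$ be the least $\ell^1$ norm of a flow on the grid edges with divergence $f$. This is the $1$-Wasserstein norm for the $\ell^1$ ground distance. For $f,g$ in a given finite subset of $\mathcal F$, and small $\varepsilon>0$,
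\[
d_W^2(\mu_0+\varepsilon f,\mu_0+\varepsilon g)=\varepsilon\|f-g\| .
\]
The lower bound holds because $|z|_2^2\ge|z|_1$ on $\Z^2$. For the upper bound, move $\varepsilon$ times an optimal flow between neighbouring points and leave the remaining mass in place.

By Tychonoff's theorem, there is consequently a squared Hilbertian distance $N$ on $\mathcal F$ such that $\|f-g\|\le N(f,g)\le D^2\|f-g\|$. Averaging over translations with an invariant mean, we may assume that $N(f,g)=q(f-g)$. Averaging $t^{-1}q(tf)$ over the multiplicative group of $t>0$, we may also assume that $q$ is homogeneous of degree one. The function $q$ is even and negative definite, and it is continuous because $\sqrt q$ is subadditive and $q\le D^2\|\cdot\|$. Thus $e^{-q}$ is the characteristic function of a symmetric $1$-stable law. By L\'evy's representation \cite[Section 2.4]{ST}, $q(f)=\int|\langle f,\zeta\rangle|\,dm(\zeta)$ for some measure $m$. So $\mathcal F$ embeds into $L^1$ with distortion $D^2$. For large $n$ this contradicts \cite{NS}.
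\end{proof}

\end{document}
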